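\documentclass[12pt,oneside]{article}

\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{amsmath}

\title{Rigidity and Flexibility for Actions of Kazhdan Groups on Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\supp}{supp}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}

\begin{document}
\maketitle

\begin{abstract}
We study actions on tori of arbitrary discrete groups with Kazhdan's property (T). First, we prove that every affine action of such a group with ergodic linear part is smoothly locally rigid, in the sense that all nearby $C^\infty$ actions are $C^\infty$ conjugate to affine actions. This covers every weakly hyperbolic affine action. The group need not be a lattice, and no form of superrigidity is used. Its place is taken by a vanishing theorem for cohomology with coefficients in $\ell^p$ spaces, where $p>0$ is small and the representation may grow at any given exponential rate.

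Second, we show that this rigidity requires high regularity. For each finite $r$ we construct a Kazhdan group and an infinite dimensional family of volume preserving $C^r$ Anosov actions on $\T^6$ which deform a linear action. No other member of the family is semiconjugate to an affine action by a map homotopic to the identity. Thus the semiconjugacy theorem for weakly hyperbolic lattice actions on tori does not extend to Kazhdan groups.
\end{abstract}

\section{Introduction}
In this article we ask how much of the rigidity theory for lattice actions on tori follows from Kazhdan's property (T) alone. The question is suggested by Schmidt's work \cite{Sch} on weakly hyperbolic actions, those for which the stable distributions of finitely many partially hyperbolic elements span the tangent bundle. He considers $C^2$ volume preserving actions of this kind on a torus which lift to the universal cover. Using only property (T), he shows that the induced representation on the fundamental group has no isometric summand. To pass from there to a semiconjugacy with an affine action he needs a theorem of Margulis and Qian \cite{MQ}. That theorem rests on superrigidity, so the group must then be a higher rank lattice.

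For such lattices much is known. Local rigidity of affine actions was established in increasing generality in \cite{H}, \cite{KLZ}, \cite{KS}, \cite{MQ} and \cite{FM2}. Global theorems include those of Brown, Rodriguez Hertz and Wang on nilmanifolds \cite{BRHW} and the recent classification of volume preserving Anosov actions by Lee and Maldonado \cite{LMa}. For lattices in $\mathrm{Sp}(n,1)$ and $F_4^{-20}$, which also have a form of superrigidity, see the work of Hitchman discussed in \cite{F}. The smooth rigidity theorems known to us for \emph{arbitrary} Kazhdan groups concern actions with no hyperbolicity. Fisher and Margulis proved that isometric actions are locally rigid \cite{FM1}, and Lee and Miller recently proved that a measurable invariant metric for a measure preserving action gives a smooth one \cite{LMi}. The difficulty with other actions is that the equations to be solved have coefficients in representations of exponential growth. Property (T) concerns unitary representations, and even Lafforgue's strong property (T) \cite{Laf} allows only a small rate of growth.

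Our main result, Theorem 5.2, is that property (T) nevertheless suffices. \emph{Let $\Gamma$ be any discrete Kazhdan group acting affinely on a torus, with ergodic linear part. Then every $C^\infty$ action of $\Gamma$ sufficiently close to this one is $C^\infty$ conjugate to an affine action.} The perturbed action is not assumed to preserve a measure. The affine action is not assumed to be faithful, semisimple or hyperbolic. For example, the theorem applies to the actions on $\T^n$ of $\SL(n,\Z[t])$ for $n\ge3$ and of $\Aut(F_n)$ for $n\ge6$, since these groups have property (T) (\cite{EJ}, \cite{KKN}). Theorem 7.3 adds that among smooth Anosov actions of a Kazhdan group on a torus, those smoothly conjugate to affine actions form a union of connected components.

Our second result, Theorem 6.3, goes in the opposite direction. \emph{For every finite $r$ there is a Kazhdan group with volume preserving $C^r$ Anosov actions on $\T^6$, arbitrarily $C^r$ close to a linear action, that are not semiconjugate to any affine action by a map homotopic to the identity.} These actions have a fixed point and lift to $\R^6$. Hence the semiconjugacy theorem \cite[Corollary 5.3]{Sch} is false for Kazhdan groups in every finite regularity. It follows as well that the number of derivatives needed in Theorem 5.2 cannot be bounded in terms of the image of the affine action. We leave open whether every $C^\infty$ Anosov action of a Kazhdan group on a torus is conjugate to an affine action.

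The proof of Theorem 5.2 starts from two observations. The Fourier coefficients of a smooth function lie in $\ell^p$ for every $p>0$. When $p$ is small, the distance $|v-w|^p$ is nearly an ultrametric, and any given invertible linear map is nearly an isometry for it. The cohomological equation then becomes an almost discrete problem, which property (T) lets us solve by a majority vote (Theorem 3.3). We believe this passage from smooth to discrete is new. The discrete argument is related to the use of property (T) in percolation \cite{LS} and in the rigidity of cocycles with countable targets (\cite{Hj}, \cite{Fu}). The limiting argument within it follows \cite{Sha} and \cite{FM1}. Summation of Fourier coefficients along dual orbits and the form of the final iteration are as in Damjanovi\'c and Katok \cite{DK}. The groups in Theorem 6.3 are modeled on the expander codes of \cite{Ta} and \cite{SS}.

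\section{Background}
Here we fix notation and state the known results that we use. Except in Section 6, $\Gamma$ is a discrete group with property (T). Such a group is finitely generated. We fix a finite symmetric generating set $S$ containing the identity $e$, and let $B_R=S^R$ denote the ball of radius $R$. The constants $C$ and $C_r$ may change from line to line.

\subsection{Actions on Tori}
An action $\alpha$ of $\Gamma$ on $\T^n=\R^n/\Z^n$ is \textit{affine} if $\alpha(\gamma)x=\pi(\gamma)x+\beta(\gamma)$, where $\beta(\gamma)\in\T^n$ and $\pi:\Gamma\to\GL(n,\Z)$ is a homomorphism, called the \textit{linear part}. The group acts on frequencies $k\in\R^n$ by $\gamma k={}^t\pi(\gamma)^{-1}k$. We call $\pi$ \textit{ergodic} if there is no finite orbit in $\Z^n\setminus\{0\}$. This is equivalent to ergodicity of the linear action for Lebesgue measure.

An action is \textit{Anosov} if some element acts by an Anosov diffeomorphism. An affine action which is Anosov, or more generally weakly hyperbolic, has ergodic linear part. Indeed, the identity $\langle k,v\rangle=\langle\gamma^jk,\pi(\gamma)^jv\rangle$ shows that a frequency with finite orbit annihilates every stable subspace.

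\begin{Thm}\cite{Fr}, \cite{Ma}
Let $f$ be an Anosov diffeomorphism of $\T^n$ with lift $A+p$, where $A$ is linear and $p$ is periodic. Then $A$ is hyperbolic, the equation $w\circ f+p=Aw$ has a unique continuous solution $w:\T^n\to\R^n$, and $\id+w$ is a homeomorphism of $\T^n$.
\end{Thm}

The unstable and stable components of the solution are $\sum_{j\ge0}A^{-j-1}p^u\circ f^j$ and $-\sum_{j\ge1}A^{j-1}p^s\circ f^{-j}$. In particular $w$ depends continuously on the lift.

\subsection{Kazhdan's Property (T)}
The group $\Gamma$ has \textit{property (T)} if each unitary representation that almost has invariant vectors has a nonzero invariant vector. The property passes to quotients, extensions and finite index subgroups. Our reference for this subsection is \cite{BHV}.

Let $\mathcal V$ be a $\Gamma$-module. An \textit{$R$-cochain} is a map $c:B_R\to\mathcal V$. For such a map, and for $u\in\mathcal V$, we put
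$$\partial c(\gamma,g)=c(\gamma)+\gamma c(g)-c(\gamma g),\qquad \partial u(g)=u-gu,$$
where the first expression is defined when $\gamma,g,\gamma g\in B_R$. Note that $\partial\partial u=0$. When we measure the size of $c$ or $\partial c$, we always take the maximum over its finitely many values. The space $Z^1(\Gamma,\mathcal V)$ of \textit{cocycles} consists of the maps defined on all of $\Gamma$ with $\partial c=0$. Its quotient by the \textit{coboundaries} $\partial u$ is $H^1(\Gamma,\mathcal V)$.

\begin{Thm}[Delorme]\cite[Theorem 2.12.4]{BHV}
Every cocycle with values in an orthogonal representation of $\Gamma$ on a real Hilbert space is a coboundary.
\end{Thm}

A symmetric kernel $K$ vanishing on the diagonal is \textit{conditionally negative} if $\sum\sigma(g)\sigma(g')K(g,g')\le0$ for each finitely supported real function $\sigma$ of total mass zero.

\begin{Lem}
In the following statements, $\lambda$ denotes an orthogonal or unitary representation of $\Gamma$, and $v$ a vector orthogonal to the invariant vectors.
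\begin{itemize}
\item[(a)] There is $\kappa>0$ such that $\max_{s\in S}\|\lambda(s)v-v\|\ge\kappa\|v\|$ for all $\lambda$ and $v$.
\item[(b)] For each $\eta>0$ there is a list $g_1,\ldots,g_N$ in $\Gamma$ such that $\|\frac1N\sum_j\lambda(g_j)v\|\le\eta\|v\|$ for all $\lambda$ and $v$.
\item[(c)] Each left invariant conditionally negative kernel on $\Gamma$ has the form $K(g,g')=\|\lambda(g)v-\lambda(g')v\|^2$ for some $\lambda$ and $v$.
\end{itemize}
\end{Lem}

\begin{proof}
Part (a) is a standard form of the definition. Since $e\in S$, part (a) and the parallelogram law show that averaging over $S$ contracts $v$ by a fixed factor less than one. For (b), list all words of a sufficiently large length. In (c) we have $K(g,g')=\|c(g)-c(g')\|^2$ for a cocycle $c$ (\cite[Section 2.10]{BHV}), and Theorem 2.2 applies.
\end{proof}

\subsection{Estimates for Smooth Maps}
For integers $r\ge0$, let $\|u\|_r=\max_{j\le r}\sup\|D^ju\|$ denote the $C^r$ norm of a vector valued function on $\T^n$. The following inequalities are classical (see \cite[Appendix A]{Ho}).

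\begin{Lem}
Let $u,v:\T^n\to\R^n$ and $0\le j\le r$.
\begin{itemize}
\item[(a)] If $r\ge1$, then $\|u\|_j\le C_r\|u\|_0^{1-j/r}\|u\|_r^{j/r}$.
\item[(b)] There are linear operators $P_t:C^0\to C^\infty$, $t\ge1$, such that $\|P_tu\|_r\le C_rt^{r-j}\|u\|_j$ and $\|u-P_tu\|_0\le C_rt^{-r}\|u\|_r$.
\item[(c)] If $\|v\|_1\le\frac12$, then $\id+v$ has an inverse $\id+v^-$ with $\|v^-\|_r\le C_r\|v\|_r$, and $\|u\circ(\id+v)\|_r\le C_r(\|u\|_r+\|u\|_1\|v\|_r)$.
\item[(d)] If $\|v\|_r\le\frac12$, then $\|u\circ(\id+v)-u\|_r\le C_r\|u\|_{r+1}\|v\|_r$.
\end{itemize}
\end{Lem}

\section{Partitions, Majorities, and $\ell^p$ Cohomology}
In this section we prove the vanishing theorem on which local rigidity rests. We begin with a combinatorial statement about families of partitions which are almost equivariant. Later the partitions will come from grouping together the values of a cochain that are close at a given scale.

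\begin{Def}
A \textit{system of radius $R$} consists of a countable $\Gamma$-set $X$ with no finite orbit and, for each $x\in X$, an equivalence relation $\sim_x$ on $B_R$. We require that $\sim_x$ have a single class for all but finitely many $x$. A point $x$ is \textit{split} if $s\not\sim_xe$ for some $s\in S$. It is \textit{defective} if the equivalence
$$\gamma g\sim_x\gamma g'\iff g\sim_{\gamma^{-1}x}g'$$
fails for some $\gamma,g,g'\in B_R$ with $\gamma g,\gamma g'\in B_R$. We write $D$ for the number of split points and $E$ for the number of defective points. Both are finite.

Let $\nu$ be a probability measure on $\Gamma$ with $S\cdot\supp\nu\subset B_R$, and let $s\nu$ denote its left translate by $s$. The point $x$ is \textit{decided} if there is a class $P$ of $\sim_x$ such that $(s\nu)(P)>\frac12$ for every $s\in S$.
\end{Def}

\begin{Lem}
For each $\epsilon>0$ there are an integer $R_0$ and a probability measure $\nu$ with $S\cdot\supp\nu\subset B_{R_0}$ having the following property. For each $R\ge R_0$ there is a constant $C$ such that every system of radius $R$ has at most $\epsilon D+CE$ undecided points.
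\end{Lem}

\begin{proof}
Let $\eta>0$, to be chosen at the end, and let $\nu$ be the uniform distribution on the list in Lemma 2.3(b). Given a system, define a pseudometric on $B_R$ by
$$K(g,g')=\#\{x\in X: g\not\sim_xg'\}.$$
For a function $\sigma$ on $B_R$ of total mass zero, put
\begin{equation}\label{energy}
Q(\sigma)=-\sum_{g,g'}\sigma(g)\sigma(g')K(g,g')=\sum_{x\in X}\ \sum_{P\in B_R/\sim_x}\sigma(P)^2.
\end{equation}
Thus $K$ is conditionally negative. We have $K(e,s)\le D$ for $s\in S$, and $|K(\gamma g,\gamma g')-K(g,g')|\le E$ when $\gamma,g,g',\gamma g,\gamma g'\in B_R$. By the triangle inequality, $K(e,g)\le j(D+E)$ for $g\in B_j$, $j\le R$.

We claim that when $R$ is large enough, every system of radius $R$ satisfies
\begin{equation}\label{small}
Q_0:=\max_{s\in S}Q(s\nu-\nu)\le9\eta^2\kappa^{-2}(D+RE).
\end{equation}
Otherwise there are counterexamples with $R\to\infty$. For these $D+RE>0$, since $D=E=0$ forces $K=0$. The kernels $K/(D+RE)$ are pointwise bounded, so a subsequence converges to a kernel $K_\infty$ on $\Gamma$. It is conditionally negative and left invariant, and $K_\infty(e,s)\le1$ for $s\in S$. By Lemma 2.3, $K_\infty(g,g')=\|\lambda(g)v-\lambda(g')v\|^2$ with $v$ orthogonal to the invariant vectors and $\|v\|\le\kappa^{-1}$. Hence $Q(s\nu-\nu)/(D+RE)$ converges to
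$$2\|\lambda(s)\lambda(\nu)v-\lambda(\nu)v\|^2\le8\eta^2\kappa^{-2}$$
for each $s\in S$. This contradiction proves the claim.

Next define the finitely supported function $q(x)=1-\max_P\nu(P)$, where $P$ runs over the classes of $\sim_x$. If $x$ is not defective, then $q(s^{-1}x)=1-\max_P(s\nu)(P)$, with $P$ running over the same classes. By (\ref{energy}),
$$\sum_x|q(s^{-1}x)-q(x)|^2\le Q_0+E\qquad(s\in S).$$
Since $X$ has no finite orbit, $\ell^2(X)$ has no nonzero invariant vector. Lemma 2.3(a) gives $\sum_xq(x)^2\le\kappa^{-2}(Q_0+E)$.

A point $x$ is decided if $q(x)<\frac14$ and $|(s\nu)(P)-\nu(P)|<\frac14$ for all $s\in S$ and all classes $P$ of $\sim_x$. The number of undecided points is therefore at most
$$16\kappa^{-2}(Q_0+E)+16|S|Q_0.$$
By (\ref{small}) this is at most $\epsilon D+CE$, provided $\eta$ is small in terms of $\epsilon$, $\kappa$ and $|S|$.
\end{proof}

From now on $\nu$ and $R_0$ are those given by Lemma 3.1 for $\epsilon=1/(8|S|)$.

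\begin{Def}
A \textit{$\Gamma$-bundle} consists of a countable $\Gamma$-set $X$ with no finite orbit, Banach spaces $V_x$ for $x\in X$, and an action of $\Gamma$ on their disjoint union by linear maps $\gamma:V_x\to V_{\gamma x}$. It has \textit{distortion at most $\Lambda$}, where $\Lambda\ge1$, if these maps have norm at most $\Lambda$ for all $\gamma\in S$. The group acts on sections by $(\gamma u)(x)=\gamma(u(\gamma^{-1}x))$. For $0<p\le1$ we put
$$[u]_p=\sum_{x\in X}|u(x)|^p=\int_0^\infty\#\{x:|u(x)|>\tau\}\,d(\tau^p),$$
and we write $\ell^p$ for the space of sections with $[u]_p<\infty$. It is complete for the metric $[u-v]_p$.
\end{Def}

The next proposition halves the size of an approximate cocycle. The correcting section is obtained by choosing at each point $x$ a value $c(g)(x)$ which is close to the majority of the others.

\begin{Prop}
For each $R\ge R_0$ and $\Lambda\ge1$ there are $p_0\in(0,1]$ and $C$ with the following property. Consider a $\Gamma$-bundle of distortion at most $\Lambda$, let $0<p\le p_0$, and let $c$ be an $R$-cochain with values in $\ell^p$. Put $a(c)=\max_{s\in S}[c(s)]_p$. Then
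\begin{equation}\label{ball}
[c]_p\le R\,(2a(c)+[\partial c]_p),
\end{equation}
and there is a section $u$ with $[u]_p\le|B_R|\,[c]_p$ such that
$$a(c-\partial u)\le\tfrac12a(c)+C[\partial c]_p.$$
\end{Prop}

\begin{proof}
Write $a=a(c)$, $b=[\partial c]_p$ and $L=4\Lambda^R$. We take $p_0$ so small that $L^{p_0}\le2$, and will decrease it once more below. The constants $C$ in this proof depend only on $\Gamma$, $S$ and $R$. For $g\in B_R$ and any section $v$ we have $[gv]_p\le2[v]_p$. So (\ref{ball}) follows by induction from $c(gs)=c(g)+gc(s)-\partial c(g,s)$.

We first define $u$. For $x\in X$ and $g,g'\in B_R$ put
$$d_x(g,g')=|c(g)(x)-c(g')(x)|.$$
Let $\varrho_x(g)$ be the least $\varrho\ge0$ such that $\nu\{g':d_x(g,g')\le\varrho\}>\frac12$. Choose $g_x\in B_R$ minimizing $\varrho_x$, and set $u(x)=c(g_x)(x)$. Clearly $[u]_p\le|B_R|\,[c]_p$.

Next we associate a system to each scale $\tau>0$. Call $x$ \textit{regular} if none of the numbers $d_x(g,g')$ lies in $(\tau/L,\tau]$ and all of the numbers $|\partial c(\gamma,g)(x)|$ are at most $\tau/L$. For regular $x$, declare $g\sim_xg'$ when $d_x(g,g')\le\tau$, or equivalently when $d_x(g,g')\le\tau/L$. This relation is transitive because $L\ge2$. For irregular $x$, let $\sim_x$ have a single class. Since $c$ takes values in $\ell^p$, this is a system of radius $R$, and the number $I(\tau)$ of irregular points is finite.

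Suppose that $x$ and $y=\gamma^{-1}x$ are both regular. When $\gamma,g,g',\gamma g,\gamma g'\in B_R$,
$$c(\gamma g)(x)-c(\gamma g')(x)=\gamma\big(c(g)(y)-c(g')(y)\big)-\partial c(\gamma,g)(x)+\partial c(\gamma,g')(x).$$
Thus if one of the numbers $d_x(\gamma g,\gamma g')$ and $d_y(g,g')$ is at most $\tau/L$, the other is at most $3\Lambda^R\tau/L\le\tau$. This proves
\begin{equation}\label{equiv}
\gamma g\sim_x\gamma g'\iff g\sim_yg'.
\end{equation}
In particular the number of defective points satisfies $E(\tau)\le|B_R|\,I(\tau)$.

Observe also that if $x$ is regular and a class $P$ of $\sim_x$ has $\nu(P)>\frac12$, then $g_x\in P$. Indeed, $\varrho_x\le\tau$ on $P$, so $\varrho_x(g_x)\le\tau$, and the class of $g_x$ also has measure greater than $\frac12$.

Now fix $s\in S$. Suppose that $x$ is decided, with class $P$, and that $x$ and $y=s^{-1}x$ are regular. Since $e\in S$, the observation gives $g_x\in P$. The set $\{g\in\supp\nu:sg\in P\}$ has $\nu$-measure greater than $\frac12$. By (\ref{equiv}) it lies in one class of $\sim_y$, and that class contains $g_y$. For any $g$ in this set,
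$$(c-\partial u)(s)(x)=\partial c(s,g)(x)+\big(c(sg)(x)-u(x)\big)+s\big(u(y)-c(g)(y)\big),$$
and the right side has norm at most $(2+\Lambda)\tau/L\le\tau$. Lemma 3.1 therefore gives
\begin{equation}\label{count}
\#\{x:|(c-\partial u)(s)(x)|>\tau\}\le\epsilon D(\tau)+CE(\tau)+2I(\tau)\le\epsilon D(\tau)+CI(\tau).
\end{equation}

It remains to integrate against $d(\tau^p)$. A split point has $d_x(s',e)>\tau$ for some $s'\in S$, so $\int D\,d(\tau^p)\le2|S|a$. For $d\ge0$, the set of $\tau$ with $d\in(\tau/L,\tau]$ has measure $(L^p-1)d^p$, and the set of $\tau$ with $d>\tau/L$ has measure $L^pd^p\le2d^p$. Using (\ref{ball}), we get
$$\int I\,d(\tau^p)\le|B_R|^2\big(2(L^p-1)[c]_p+2b\big)\le C\big((L^p-1)a+b\big).$$
Since $\epsilon=1/(8|S|)$, the integral of (\ref{count}) is
$$[(c-\partial u)(s)]_p\le\tfrac14a+C(L^p-1)a+Cb.$$
We finish by taking $p_0$ so small that $C(L^{p_0}-1)\le\frac14$.
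\end{proof}

\begin{Thm}
For each $R\ge R_0$ and $\Lambda\ge1$ there are $p_0\in(0,1]$ and $C$ such that the following holds for every $\Gamma$-bundle of distortion at most $\Lambda$ and every $0<p\le p_0$. Each $R$-cochain $c$ with values in $\ell^p$ satisfies
$$\inf_{u\in\ell^p}\,[c-\partial u]_p\le C\,[\partial c]_p.$$
Moreover $H^1(\Gamma,\ell^p)=0$.
\end{Thm}

\begin{proof}
Apply Proposition 3.2 repeatedly, obtaining $c_0=c$ and $c_{j+1}=c_j-\partial u_j$. Since $\partial c_j=\partial c$, we have $a(c_j)\le2^{-j}a(c)+2C[\partial c]_p$. The inequality now follows from (\ref{ball}). If $c$ is a cocycle, then $[u_j]_p$ decays geometrically, so $u=\sum u_j$ converges in $\ell^p$. The cocycles $c$ and $\partial u$ agree on $S$, hence on $\Gamma$.
\end{proof}

\section{Smooth Cocycles are Cohomologous to Constants}
In this section we fix an ergodic homomorphism $\pi:\Gamma\to\GL(n,\Z)$ and an arbitrary representation $\theta$ of $\Gamma$ on a finite dimensional real vector space $V$. An affine action $\alpha$ with linear part $\pi$ makes the functions $u:\T^n\to V$ into a $\Gamma$-module, by
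$$\gamma u=\theta(\gamma)\,u\circ\alpha(\gamma)^{-1}.$$
Applied to Fourier coefficients, Theorem 3.3 shows that an approximate cocycle of mean zero is close to a coboundary. It gives no useful bound on high derivatives of the solution. We obtain such bounds by computing the solution in a second way, as a sum along paths of frequencies that escape to infinity. The next lemma provides the paths. Put $X=\Z^n\setminus\{0\}$.

\begin{Lem}
There are a finite set $F\subset\Gamma$, an integer $a\ge1$, and elements $\gamma_k\in F$ for $k\in X$, such that the map $\Phi(k)=\gamma_kk$ satisfies
$$|\Phi^j(k)|\ge C^{-1}\max\big(|k|,\,2^j|k|^{-a}\big)\qquad(k\in X,\ j\ge0).$$
\end{Lem}

\begin{proof}
Let $W\subset\R^n$ be the subspace of frequencies with bounded orbit, and let $W_1/W$ be the subspace of vectors with bounded orbit in $\R^n/W$. The group preserves inner products on $W$ and on $W_1/W$. Its action on $W_1$ is block triangular, and the off-diagonal block defines a cocycle in the orthogonal representation $\Hom(W_1/W,W)$. By Theorem 2.2 this cocycle is bounded. Hence $W_1=W$, and every nonzero vector of $\R^n/W$ has unbounded orbit.

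The statement does not depend on the norm, so we use an inner product whose restriction to $W$ is invariant. Write $k=k'+k''$ with $k'\in W$ and $k''\perp W$. By compactness of the unit sphere in $\R^n/W$, there is a finite set $F$ from which we can choose $\gamma_k$ with $|(\gamma_kk)''|\ge2|k''|$. Put $k_j=\Phi^j(k)$. Then $|k_j''|\ge2^{j-i}|k_i''|$ for $i\le j$, and $|k_{i+1}'|\ge|k_i'|-C|k_i''|$. Therefore
$$|k'|\le|k_j'|+C\sum_{i<j}|k_i''|\le|k_j'|+C|k_j''|.$$
We conclude that $|k_j|\ge C^{-1}|k|$ and $|k_j|\ge2^j|k''|$.

It remains to show that $|k''|\ge C^{-1}|k|^{-a}$. Lemma 2.3(a), applied to indicator functions in $\ell^2(X)$, gives $|SA|\ge(1+\kappa^2/2)|A|$ for finite $A\subset X$. So $B_jk$ has at least $(1+\kappa^2/2)^j$ elements. Let $\Lambda_0\ge2$ bound the norms of the generators acting on frequencies. If $\Lambda_0^j|k''|\le1$, then $B_jk$ lies in the ball of radius $|k|+1$, which contains at most $C(1+|k|)^n$ integer points. This forces $j\le C\log(2+|k|)$. Taking for $j$ the least integer above this bound, we obtain $|k''|>\Lambda_0^{-j}\ge C^{-1}|k|^{-a}$ for a suitable $a$.
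\end{proof}

\begin{Prop}
There are integers $R,\ell\ge1$ and constants $C,C_r$, depending on $\pi$ and $\theta$ but not otherwise on $\alpha$, with the following property. For each $R$-cochain $c$ with values in $C^\ell(\T^n,V)$ there are a cocycle $z\in Z^1(\Gamma,V)$ and a continuous function $u:\T^n\to V$ such that
$$\max_{g\in B_R}|z(g)|\le C\|c\|_0,\qquad\|c-z-\partial u\|_0\le C\|\partial c\|_\ell,$$
and such that $\|u\|_r\le C_r\|c\|_{r+\ell}$ for every $r\ge0$ for which $c$ is of class $C^{r+\ell}$.
\end{Prop}

\begin{proof}
Let $Z_R$ be the space of $R$-cochains $z$ with values in $V$ and $\partial z=0$. Such a cochain is determined by its restriction to $S$. These restrictions form a decreasing sequence of subspaces of $V^S$, which must stabilize. Hence for large $R$ every element of $Z_R$ extends to a cocycle on $\Gamma$. Fix such an $R$, with $R\ge R_0$ and $F\subset B_R$.

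Let $\bar c$ be the mean of $c$ over the torus, and let $z$ be its image under a fixed linear projection onto $Z_R$. Finite dimensional linear algebra gives $|z|\le C\|c\|_0$ and $|\bar c-z|\le C|\partial\bar c|\le C\|\partial c\|_0$. We may therefore assume that $c$ has mean zero and look for $u$ alone. We may also allow complex values, and take real parts at the end.

For $k\in X$, let $V_k$ be the space of functions $ve^{2\pi i\langle k,x\rangle}$ with $v\in V\otimes\mathbb C$, normed by $|v|$. An element $\gamma$ maps $V_k$ to $V_{\gamma k}$ by $\theta(\gamma)$ times a scalar of modulus one. We identify a function of mean zero with the section given by its Fourier series, and we put $|w|_r=\sup_k|k|^r|w(k)|$. Then
$$|w|_r\le C_r\|w\|_r,\qquad\|w\|_r\le C_r|w|_{r+n+1}.$$

Define linear operators on sections and on cochains by
$$(Tw)(k)=\gamma_k^{-1}\big(w(\Phi k)\big),\qquad(Jc)(k)=c(\gamma_k^{-1})(k),$$
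so that $J\partial w=w-Tw$. Let $\Theta=\max_{\gamma\in F}\|\theta(\gamma)^{-1}\|$, choose an integer $\sigma\ge1$ with $2^\sigma\ge2\Theta$, and put $m=(a+1)\sigma$. By Lemma 4.1,
$$|\Phi^jk|^{-r-m}=|\Phi^jk|^{-r-a\sigma}\,|\Phi^jk|^{-\sigma}\le C_r|k|^{-r}2^{-j\sigma}.$$
Hence $|T^jw|_r\le C_r2^{-j}|w|_{r+m}$ for all $r\ge0$. It follows that the linear operator $\Sigma c=\sum_{j\ge0}T^jJc$ satisfies
\begin{equation}\label{sigma}
|\Sigma c|_r\le C_r|c|_{r+m},\qquad\Sigma\partial w=w\quad\text{whenever }|w|_m<\infty.
\end{equation}
We take $u=\Sigma c$. Then $\|u\|_r\le C_r\|c\|_{r+m_1}$, where $m_1=m+n+1$.

To estimate $c-\partial u$, multiply the norm on $V_k$ by $|k|^{m_1}$. This gives a $\Gamma$-bundle over $X$ whose distortion is bounded in terms of $\pi$, $\theta$ and $m_1$. Let $p=p_0$ be given by Theorem 3.3, and put $\ell=m_1+\lceil(n+1)/p\rceil$. In this bundle,
$$|w|_{m_1}\le[w]_p^{1/p}\le C|w|_\ell.$$
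For each $w\in\ell^p$, (\ref{sigma}) gives $c-\partial u=(1-\partial\Sigma)(c-\partial w)$, and so
$$\|c-\partial u\|_0\le C|c-\partial u|_{n+1}\le C|c-\partial w|_{m_1}\le C[c-\partial w]_p^{1/p}.$$
By Theorem 3.3, the infimum of the right side over $w$ is at most $C[\partial c]_p^{1/p}\le C\|\partial c\|_\ell$.
\end{proof}

\begin{Cor}
For every affine action of a Kazhdan group on $\T^n$ with ergodic linear part, and every finite dimensional real representation $V$, the inclusion of the constant functions induces an isomorphism
$$H^1(\Gamma,V)\cong H^1(\Gamma,C^\infty(\T^n,V)).$$
\end{Cor}

\begin{proof}
Surjectivity is the case $\partial c=0$ of Proposition 4.2. Injectivity follows by taking means.
\end{proof}

\section{Affine Actions are Locally Rigid}
In this section $\pi$ is again ergodic, and we take $V=\R^n$ and $\theta=\pi$. Let $R$ and $\ell$ be as in Proposition 4.2. If $\alpha$ is affine with linear part $\pi$, the module structure satisfies
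$$\alpha(\gamma)\circ(\id+u)\circ\alpha(\gamma)^{-1}=\id+\gamma u.$$
For $z\in Z^1(\Gamma,\R^n)$, the formula $(\alpha+z)(\gamma)x=\alpha(\gamma)x+z(\gamma)$ defines another affine action with the same linear part. If an action $\rho$ is close to $\alpha$, we write
$$\rho(\gamma)=(\id+c(\gamma))\circ\alpha(\gamma)\qquad(\gamma\in B_R)$$
with $c(\gamma):\T^n\to\R^n$ small, and we call $c$ the \textit{displacement} of $\rho$ from $\alpha$. We will remove the displacement by a rapidly convergent iteration. The affine action changes at each step, so it matters that the constants in Proposition 4.2 do not depend on its translation part.

\begin{Lem}
There are $\delta>0$ and constants $C,C_r$, depending only on $\Gamma$, $S$ and $\pi$, with the following property. Let $\rho$ be a $C^{\ell+1}$ action whose displacement $c$ from $\alpha$ satisfies $\|c\|_{\ell+1}\le\delta$, and let $t\ge1$. Then there are $z\in Z^1(\Gamma,\R^n)$ and a smooth map $w:\T^n\to\R^n$, with $\max_{B_R}|z|\le C\|c\|_0$ and $\|w\|_j\le C_j\|c\|_{j+\ell}$ for all $j$, such that the displacement $c'$ of $(\id+w)^{-1}\rho\,(\id+w)$ from $\alpha+z$ satisfies
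$$\|c'\|_0\le C\|c\|_{\ell+1}^2+C_rt^{\ell-r}\|c\|_r,\qquad\|c'\|_r\le C_rt^\ell\|c\|_r$$
for every $r\ge\ell+1$ for which $\rho$ is of class $C^r$.
\end{Lem}

\begin{proof}
Since $\rho$ and $\alpha$ are actions, $\id+c(\gamma g)=(\id+c(\gamma))\circ(\id+\gamma c(g))$ on the torus when $\gamma,g,\gamma g\in B_R$. As $c$ is small, this identity also holds on $\R^n$. Thus
$$\partial c(\gamma,g)=c(\gamma)-c(\gamma)\circ(\id+\gamma c(g)),$$
and Lemma 2.4(d) gives $\|\partial c\|_\ell\le C\|c\|_{\ell+1}^2$.

Take $z$ and $u$ from Proposition 4.2 and put $w=P_tu$. By Lemma 2.4(b),
$$\|w\|_j\le C_j\|c\|_{j+\ell},\qquad\|w\|_r\le C_rt^\ell\|c\|_r,\qquad\|u-w\|_0\le C_rt^{\ell-r}\|c\|_r.$$
The new displacement is given by
$$\id+c'(\gamma)=(\id+w)^{-1}\circ(\id+c(\gamma))\circ(\id+\gamma w)\circ(\id-z(\gamma)).$$
Each of the four factors is within $C\|c\|_{\ell+1}\le C\delta$ of the identity in the $C^1$ norm. For small $\delta$, Lemma 2.4(c) gives the bound on $\|c'\|_r$. Lemma 2.4(d) with $r=0$ gives
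$$\|c'-(c-z-\partial w)\|_0\le C\|c\|_{\ell+1}^2.$$
Finally, $\|c-z-\partial w\|_0\le C\|\partial c\|_\ell+C\|u-w\|_0$ by Proposition 4.2.
\end{proof}

\begin{Thm}
Let $\Gamma$ be a discrete group with property (T), and let $\alpha$ be an affine action of $\Gamma$ on $\T^n$ with ergodic linear part. There is an integer $r_0$ with the following property. If $\rho:\Gamma\to\Diff^{r_0}(\T^n)$ is an action and $\rho(s)$ is sufficiently $C^{r_0}$ close to $\alpha(s)$ for each $s\in S$, then there are a $C^1$ diffeomorphism $\psi$ and a cocycle $z\in Z^1(\Gamma,\R^n)$ such that
$$\psi\circ\rho(\gamma)\circ\psi^{-1}=(\alpha+z)(\gamma)\qquad\text{for all }\gamma\in\Gamma.$$
If $\rho$ is $C^\infty$, then $\psi$ is a $C^\infty$ diffeomorphism. Moreover $z\to0$ and $\psi\to\id$ in $C^\infty$ as $\rho\to\alpha$ in $C^\infty$.
\end{Thm}

\begin{proof}
Put $r_0=20\ell$. Let $\rho_0=\rho$ and $\alpha_0=\alpha$, with displacement $c_0$. The number $\epsilon=\|c_0\|_{r_0}$ is as small as we wish, and we may assume that it is positive. Put
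$$\epsilon_j=\epsilon^{(3/2)^j},\qquad t_j=\epsilon_j^{-1/(4\ell)}.$$
We construct actions $\rho_j$ and affine actions $\alpha_j$ whose displacements satisfy
\begin{equation}\label{induct}
\|c_j\|_0\le\epsilon_j,\qquad\|c_j\|_{r_0}\le\epsilon_j^{-1}.
\end{equation}
These bounds hold for $j=0$. Assume that they hold for $j$. Since $(\ell+1)/r_0\le\frac1{10}$, Lemma 2.4(a) gives $\|c_j\|_{\ell+1}\le C\epsilon_j^{4/5}\le\delta$. Lemma 5.1 with $t=t_j$ provides $w_j$ and $z_j$, and we put
$$\rho_{j+1}=(\id+w_j)^{-1}\rho_j\,(\id+w_j),\qquad\alpha_{j+1}=\alpha_j+z_j.$$
When $\epsilon$ is small,
$$\|c_{j+1}\|_0\le C\epsilon_j^{8/5}+C\epsilon_j^{19/4-1}\le\epsilon_{j+1},\qquad\|c_{j+1}\|_{r_0}\le C\epsilon_j^{-5/4}\le\epsilon_{j+1}^{-1}.$$
This completes the induction.

We have $\max_{B_R}|z_j|\le C\epsilon_j$, so $z=\sum z_j$ is a cocycle, and it is small with $\epsilon$. Also $\rho_j=\psi_j\rho\,\psi_j^{-1}$, where $\psi_0=\id$ and $\psi_{j+1}=(\id+w_j)^{-1}\circ\psi_j$. Write $\psi_j=\id+v_j$. Then $v_{j+1}-v_j=w_j^-\circ(\id+v_j)$, so by Lemma 2.4(c),
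\begin{equation}\label{conv}
\|v_{j+1}-v_j\|_r\le C_r\|w_j\|_r(1+\|v_j\|_r)\qquad(r\ge1)
\end{equation}
as long as $\|v_j\|_1\le\frac12$. Since $\|w_j\|_1\le C\epsilon_j^{4/5}$, this last condition persists for all $j$, and $\psi_j$ converges in $C^1$ to a diffeomorphism $\psi$. Passing to the limit in $\psi_j\circ\rho(s)=\rho_j(s)\circ\psi_j$ gives the conjugacy equation on $S$, and hence on $\Gamma$.

Suppose now that $\rho$ is $C^\infty$, and let $r\ge\ell+1$. We have $\prod_{i<j}t_i^\ell\le\epsilon_j^{-1/2}$, and $\epsilon_j^{-1/2}$ grows faster than any geometric sequence. So Lemma 5.1 gives
$$\|c_j\|_r\le C_r^j\,\epsilon_j^{-1/2}\|c_0\|_r\le C_r'\,\epsilon_j^{-1}\|c_0\|_r,$$
with $C_r'$ independent of $j$ and of $\epsilon\le\frac12$. Interpolating between the norms of order $0$ and $3r$, we find $\|c_j\|_r\le C_r\epsilon_j^{1/3}\|c_0\|_{3r}^{1/3}$. Thus for every $r$ the series $\sum_j\|w_j\|_r$ converges, and its sum tends to zero as $\rho\to\alpha$ in $C^\infty$. The remaining assertions follow from (\ref{conv}).
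\end{proof}

\begin{Cor}
In the setting of Theorem 5.2, suppose that $H^1(\Gamma,\R^n)=0$. Then every $C^\infty$ action sufficiently close to $\alpha$ is $C^\infty$ conjugate to $\alpha$ itself.
\end{Cor}

\begin{proof}
If $z=\partial v$ with $v\in\R^n$, then translation by $v$ conjugates $\alpha$ to $\alpha+z$.
\end{proof}

{\bf Remark}: Ergodicity cannot be dropped. Let the Kazhdan group $\SL(3,\Z)\ltimes\Z^3$ act on $\T^3\times\T$, with $\SL(3,\Z)$ acting linearly on the first factor and $v\in\Z^3$ acting by $(x,y)\mapsto(x+g(y)v,y)$. When $g$ is small and nonconstant, this action is close to a linear one. It is not conjugate to an affine action, because the elements $v\ne0$ are homotopic to the identity and have more than one rotation vector.

\section{Rigidity Fails in Finite Regularity}
In this section we construct Kazhdan groups with Anosov actions that are not affine. Put $H=\SL(3,\Z)$, and recall that $H$ and $H\ltimes\Z^3$ have property (T) \cite{BHV}. Our groups are generated by the linear action of $H\times H$ on $\T^3\times\T^3$ together with finitely many shears $(x,y)\mapsto(x,y+f_j(x)v)$. We impose linear relations among the translates of the functions $f_j$. These relations are few enough to be solved in $C^r$, but they define an error correcting code good enough to force property (T). The following lemma is a standard random construction (compare \cite{SS}). Put $\delta=10^{-4}$.

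\begin{Lem}
For each $N\ge1$ there is an $N\times3N$ matrix $(a_{ij})$ of nonnegative integers with the following property. For each nonempty set $J$ of at most $3N\delta$ columns, there are more than $|J|$ rows $i$ with $\sum_{j\in J}a_{ij}=1$.
\end{Lem}

\begin{proof}
Let each column make eight independent uniform choices of a row, and let $a_{ij}$ be the number of times that column $j$ chooses row $i$. For $1\le k\le3N\delta$, the probability that some set of $k$ columns chooses fewer than $5k$ distinct rows is at most
$$\binom{3N}{k}\binom{N}{5k}\Big(\frac{5k}{N}\Big)^{8k}\le\Big(375\,e^6\frac{k^2}{N^2}\Big)^k\le50^{-k}.$$
So with positive probability this happens for no such $k$. If $8k$ choices hit at least $5k$ rows, then at least $2k$ rows are hit exactly once.
\end{proof}

By Lemma 2.3(b) there is a list $h_1,\ldots,h_{3N}$ in $H$ whose average has norm at most $\delta/2$ on the complement of the invariant vectors, in every unitary representation. (Repeat a list three times to make its length divisible by three.) Fix this list and a matrix as in Lemma 6.1. For an integer $q$, let $\mathcal M_q$ be the $\Z[H]$-module with generators $m_1,\ldots,m_{3N}$ and relations
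\begin{equation}\label{rel}
q\,m_i+\sum_ja_{ij}m_j=0,\qquad q\,h_{N+i}m_{N+i}+\sum_ja_{ij}h_jm_j=0\qquad(1\le i\le N).
\end{equation}
Define
$$\Gamma_q=(H\times H)\ltimes(\mathcal M_q\otimes\Z^3),$$
where the first copy of $H$ acts on $\mathcal M_q$ and the second acts on $\Z^3$. As in Burger's method \cite{Bu}, we study this group through invariant measures on the dual of the abelian normal subgroup.

\begin{Prop}
For every $q$, the group $\Gamma_q$ has property (T).
\end{Prop}

\begin{proof}
The dual of $\mathcal M_q\otimes\Z^3$ is the compact metrizable group $Y=\Hom(\mathcal M_q,\T^3)$. The first copy of $H$ acts on it by $(h\chi)(m)=\chi(h^{-1}m)$. For $\chi\in Y$ put
$$J(\chi)=\{j:\chi(m_j)\ne0\},\qquad J'(\chi)=\{j:\chi(h_jm_j)\ne0\}.$$
Each of these sets is empty or has more than $3N\delta$ elements. Indeed, if $0<|J(\chi)|\le3N\delta$, then Lemma 6.1 provides a row $i\notin J(\chi)$ with $\sum_{j\in J(\chi)}a_{ij}=1$. Applying $\chi$ to the first relation in (\ref{rel}) gives $\chi(m_j)=0$ for some $j\in J(\chi)$, which is absurd. The argument for $J'(\chi)$ is the same, using the second relation and a row with $N+i\notin J'(\chi)$.

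Let $Y_j=\{\chi:\chi(m_j)\ne0\}$, so that $h_jY_j=\{\chi:\chi(h_jm_j)\ne0\}$. Put $A=\bigcup_jY_j$ and $A'=\bigcup_jh_jY_j$. For an $H$-invariant probability measure $\mu$ on $Y$, define
$$b(\mu)=\frac1{3N}\sum_j\mu(Y_j)=\frac1{3N}\int|J|\,d\mu=\frac1{3N}\int|J'|\,d\mu.$$
By the first paragraph, $\mu(A)$ and $\mu(A')$ are at most $b(\mu)/\delta$. If $\mu$ is ergodic, the choice of the $h_j$ gives
\begin{align*}
b(\mu)&\le\frac1{3N}\sum_j\mu(h_jA\cap A')\\
&\le\mu(A)\mu(A')+\frac\delta2\sqrt{\mu(A)\mu(A')}\le\frac{b(\mu)^2}{\delta^2}+\frac{b(\mu)}2.
\end{align*}
So either $b(\mu)\ge\delta^2/2$ or $b(\mu)=0$. In the second case $\mu$ is the point mass at $0$, since the translates of the $m_j$ generate $\mathcal M_q$. By ergodic decomposition, every invariant $\mu$ with $b(\mu)<\delta^2/2$ has an atom at $0$.

Now consider a unitary representation of $\Gamma_q$ with a sequence $v_k$ of almost invariant unit vectors. Since $H\times H$ has property (T), we may assume that the $v_k$ are fixed by $H\times H$. The spectral measure $\mu_k$ of $v_k$ on $Y$ is then $H$-invariant. The number $\mu_k(Y_j)$ is the squared distance from $v_k$ to the space of vectors fixed by $m_j\otimes\Z^3$. This tends to zero, because $m_j\otimes\Z^3$ and the second copy of $H$ generate a quotient of the Kazhdan group $H\ltimes\Z^3$. Thus $\mu_k$ has an atom at $0$ for large $k$. The projection of $v_k$ to the vectors fixed by the normal subgroup $\mathcal M_q\otimes\Z^3$ is then nonzero, and it is fixed by $\Gamma_q$.
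\end{proof}

\begin{Thm}
For each integer $r\ge1$ there are a Kazhdan group $\Gamma$ and actions $\rho_f:\Gamma\to\Diff^r(\T^6)$, indexed by the functions $f\in C^r(\T^3,\R)$ with $f(0)=0$, having the following properties.
\begin{itemize}
\item[(a)] Each $\rho_f$ is Anosov, preserves Lebesgue measure, fixes $0$, and lifts to an action on $\R^6$.
\item[(b)] The action $\rho_0$ is linear with image $\SL(3,\Z)\times\SL(3,\Z)$, and each $\rho_f(\gamma)$ depends continuously on $f$ in the $C^r$ topology.
\item[(c)] If $f\ne0$, then no continuous map homotopic to an automorphism of $\T^6$ semiconjugates $\rho_f$ to an affine action.
\item[(d)] If $\rho_f$ and $\rho_g$ are topologically conjugate, then $g(x)=\pm f(\pm x)$.
\end{itemize}
\end{Thm}

\begin{proof}
Let $\mathcal B$ be the Banach space of $C^r$ functions on $\T^3$ vanishing at $0$. The group $H$ acts on it by the bounded operators $hf=f\circ h^{-1}$. Given $f\in\mathcal B$, put $f_{3N}=f$ and $f_j=0$ for $2N<j<3N$. We seek $f_1,\ldots,f_{2N}\in\mathcal B$ such that the $f_j$ satisfy (\ref{rel}). After applying $h_{N+i}^{-1}$ to the second relation, the system takes the form
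$$(q+U)(f_1,\ldots,f_{2N})=U'f,$$
where $U:\mathcal B^{2N}\to\mathcal B^{2N}$ and $U':\mathcal B\to\mathcal B^{2N}$ are bounded and independent of $q$. Fix an integer $q>\|U\|$. The system then has a unique solution, depending linearly and continuously on $f$. We obtain a homomorphism of $H$-modules $F_f:\mathcal M_q\to\mathcal B$ with $F_f(m_{3N})=f$.

Let $\Gamma=\Gamma_q$, and define an action on $\T^3\times\T^3$ by
$$\rho_f(h,h')(x,y)=(hx,h'y),\qquad\rho_f(m\otimes v)(x,y)=\big(x,\,y+F_f(m)(x)\,v\big).$$
The same formulas define an action on $\R^6$. If $h$ is hyperbolic, then $A=\rho_f(h,h)$ is a linear Anosov map. Parts (a) and (b) follow.

For (c), we may compose with an automorphism and so assume that the semiconjugacy is $\phi=\id+w$ with $w:\T^6\to\R^6$ continuous. Then $w\circ A-Aw$ is constant. After adding a constant to $w$ we have $w\circ A=Aw$, so $w=0$ by the uniqueness in Theorem 2.1. Thus $\phi$ is a translation and $\rho_f$ is itself affine. Looking at the elements $m_{3N}\otimes v$, we see that $f$ is constant, hence zero.

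For (d), a conjugacy $\phi$ commutes with the linear action of $H\times H$. So does its linear part $L$, and hence $L(x,y)=(\pm x,\pm y)$. By the preceding argument $L^{-1}\phi$ is a translation. It is trivial, since $0$ is the only point fixed by $H\times H$. Comparing the two actions of $m_{3N}\otimes v$ gives the result.
\end{proof}

The linear actions $\rho_0$ have the same image for all $r$, and this image is ergodic. By Theorem 5.2, the exponent $r_0$ for the group constructed here is finite. By Theorem 6.3 it is greater than $r$.

\section{Towards a Smooth Classification}
In this section $\Gamma$ is again an arbitrary Kazhdan group. We show that Theorem 5.2 persists along deformations of any size, provided that the actions remain smooth and Anosov. For this we need to know that a continuous conjugacy to an affine action is smooth. Gorodnik, Hitchman and Spatzier \cite{GHS} proved such a statement for small perturbations of Zariski dense actions. Our argument uses wave front sets, as in \cite{RT} and \cite{FKS}, through the following fact.

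\begin{Thm}\cite[Theorem 1.2]{RT}, \cite[Section 8]{FKS}
Let $f$ be a $C^\infty$ Anosov diffeomorphism, and let $u$ be a continuous function on an open set which is locally constant on the stable leaves of $f$. Then every covector in the wave front set of $u$ annihilates the stable distribution.
\end{Thm}

The regularity of the foliation needed here is that the conditional densities of volume on stable leaves are uniformly smooth along the leaves \cite{LMM}. This permits repeated integration by parts in the leaves.

\begin{Prop}
Let $\rho$ be a $C^\infty$ Anosov action of $\Gamma$ on $\T^n$, and let $\phi$ be a homeomorphism, homotopic to the identity, which conjugates $\rho$ to an affine action. Then $\phi$ is a $C^\infty$ diffeomorphism.
\end{Prop}

\begin{proof}
Let $\pi$ be the linear part of the affine action, let $f=\rho(\gamma_0)$ be Anosov, and let $V^s$ and $V^u$ be the stable and unstable subspaces of $\pi(\gamma_0)$. For each $\gamma\in\Gamma$, a lift $\tilde\phi$ maps the lifted stable and unstable leaves of $\rho(\gamma\gamma_0\gamma^{-1})$ into cosets of $\pi(\gamma)V^s$ and $\pi(\gamma)V^u$, respectively.

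Fix a nonzero covector $\xi$ on $\R^n$. The linear functionals $l$ for which $\xi$ is not in the wave front set of $l\circ\tilde\phi$ form a vector space. Let $W\subset\R^n$ be its annihilator. For each $\gamma$, the covector $\xi$ is nonzero on the stable or the unstable distribution of $\rho(\gamma\gamma_0\gamma^{-1})$. By Theorem 7.1,
$$W\subset\pi(\gamma)V^s\quad\text{or}\quad W\subset\pi(\gamma)V^u.$$
Both conditions are Zariski closed in $\pi(\gamma)$. The identity component of the Zariski closure of $\pi(\Gamma)$ is irreducible, so one of the conditions, say the first, holds throughout a finite index subgroup $\Gamma_0$. Thus $W$ lies in the $\Gamma_0$-invariant subspace $W_0=\bigcap_{\gamma\in\Gamma_0}\pi(\gamma)V^s$. By property (T), the homomorphism $\log|\det(\pi|_{W_0})|$ vanishes on $\Gamma_0$. But a positive power of $\gamma_0$ lies in $\Gamma_0$ and contracts $W_0$. Hence $W=W_0=0$. So $\phi$ has empty wave front set and is smooth.

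It remains to see that $J=|\det D\phi|$ has no zeros. We have $J=(J\circ f)\,|\det Df|$, and $J$ is not identically zero by Sard's theorem. Choose $c>0$ such that the open set $\{J>c\}$ is nonempty. Since $f$ is conjugate to a hyperbolic automorphism, its periodic points are dense and each stable leaf is dense. By compactness there is $L$ such that each stable disc of radius $L$ meets $\{J>c\}$. Let $x$ be periodic with $J(x)>0$, and take $y$ in its stable disc of radius $L$ with $J(y)>c$. Then $J(f^jx)/J(f^jy)\to1$, so
$$\frac{J(x)}{J(y)}=\prod_{j\ge0}\frac{|\det Df(f^jx)|}{|\det Df(f^jy)|}\ge C^{-1},$$
with $C$ independent of $x$. It follows that $J\ge c/C$ throughout the open set $\{J>0\}$. This set is therefore closed, and it is the whole torus.
\end{proof}

\begin{Thm}
Let $\Gamma$ be a discrete group with property (T). Give the set of $C^\infty$ Anosov actions of $\Gamma$ on $\T^n$ the topology of $C^\infty$ convergence of generators. Then the actions which are $C^\infty$ conjugate to affine actions form an open and closed subset.
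\end{Thm}

\begin{proof}
An affine Anosov action has ergodic linear part, so the subset is open by Theorem 5.2. Suppose that $\rho_i\to\rho$, that $\rho(\gamma_0)$ is Anosov, and that $\phi_i$ conjugates $\rho_i$ to an affine action. Composing with automorphisms, we may assume that the $\phi_i$ are homotopic to the identity. For large $i$, the affine actions then have the same linear part $\pi$, namely the action of $\rho$ on the fundamental group, and $\rho_i(\gamma_0)$ is Anosov.

Choose convergent lifts $A+p_i$ of the maps $\rho_i(\gamma_0)$, and write $\phi_i=\id+w_i$. Since $A-I$ is invertible, we may add a constant to $w_i$ so that $w_i\circ\rho_i(\gamma_0)+p_i=Aw_i$. By Theorem 2.1 and the formulas following it, the $\phi_i$ converge uniformly to a homeomorphism $\phi$. For each $\gamma$, the map $\phi_i\circ\rho_i(\gamma)-\pi(\gamma)\phi_i$ from $\T^n$ to itself is constant, and so is its limit. Thus $\phi$ conjugates $\rho$ to an affine action, and Proposition 7.2 applies.
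\end{proof}

\end{document}
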